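\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Problem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Regular Set Systems with Prescribed Color Classes]{On Regular Set Systems with Prescribed Color Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H_1,\dots,H_t$ be regular graphs on $n$ vertices whose degrees are bounded and add up to $n-1$. Glock, Joos, Kim, K\"uhn and Osthus conjectured that for large $n$ the edges of $K_n$ can be colored so that the $i$th color class is isomorphic to $H_i$. The Oberwolfach problem is the case of a single graph of degree two. We prove the conjecture. The proof colors an amalgamation of the host graph, and postpones the choice of a detachment until all other color classes are known.

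The argument applies to typical regular hypergraphs of any uniformity. It also settles the hypergraph Oberwolfach conjecture, the conjecture of K\"uhn and Osthus on Hamilton $\ell$-cycles, and the wreath conjecture of Baranyai and Katona when the number of vertices is large compared with the uniformity.
\end{abstract}
\subjclass[2020]{05C70, 05C65, 05C51, 05B30}
\keywords{factorization, edge-coloring, decomposition, Oberwolfach problem, wreath conjecture, amalgamation, detachment}
\maketitle

\section{Introduction}
The following array lists the 28 pairs from $\{1,\dots,8\}$.
\begin{center}
\begin{tabular}{cccccccccccc}
12&13&14&23&24&34&56&57&58&67&68&78\\
16&17&18&25&27&28&35&36&38&45&46&47\\
15&26&37&48
\end{tabular}
\end{center}
Each row is a regular graph. The first two rows have the same degree but different shapes: one is a pair of copies of $K_4$, and the other is a cube. They cannot both be given the first shape, because its complement is bipartite. We shall show that for bounded degrees such obstructions disappear once there are enough vertices.

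A {\it $k$-graph} is a family of $k$-subsets, called {\it edges}, of a vertex set, and $K_n^k$ is the complete $k$-graph on $n$ vertices. A $k$-graph is {\it $r$-regular} if every vertex lies in $r$ edges. A coloring of the edges of $G$ with colors $1,\dots,t$ has {\it shape} $(H_1,\dots,H_t)$ if its $i$th color class is isomorphic to $H_i$. Baranyai \cite{Baranyai} determined when $K_n^k$ has a coloring with regular classes of given degrees. We study the version in which the classes themselves are given.

\begin{question}\label{prob}
Let $H_1,\dots,H_t$ be regular $k$-graphs on $n$ vertices. When does $K_n^k$ have a coloring of shape $(H_1,\dots,H_t)$?
\end{question}

For $k=2$, Walecki solved the case of Hamilton cycles, and Ray-Chaudhuri and Wilson \cite{RW} solved the case of clique factors for large $n$. Glock, Joos, Kim, K\"uhn and Osthus \cite{GJKKO} solved the Oberwolfach problem, where all $H_i$ equal one $2$-regular graph, for large $n$. Their theorem also allows other regular graphs of bounded degree, provided these have small separators and a positive proportion of the classes are copies of one $2$-factor. They conjectured that neither restriction is needed. Keevash and Staden \cite{KS} settled the case of arbitrary $2$-factors, and did so in quasirandom hosts. For general bounded degree graphs and hypergraphs, one can color almost all of the edges \cite{KKOT,EJ}. The exact packing theorem of \cite{ABCT} requires many non-spanning graphs with many leaves. Our first result is the conjecture from \cite{GJKKO}.

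\begin{theorem}\label{graphs}
For every $\Delta$ there is $n_0$ with the following property. Let $n\geq n_0$, and for $1\leq i\leq t$ let $H_i$ be an $r_i$-regular graph on $n$ vertices with $r_i\leq\Delta$. Then $K_n$ has a coloring of shape $(H_1,\dots,H_t)$ if and only if $r_1+\dots+r_t=n-1$.
\end{theorem}

For a $(k-1)$-set $S$, let $N_G(S)$ be the set of vertices that extend $S$ to an edge of $G$. A $k$-graph $G$ on $n$ vertices is {\it $(\gamma,h,d)$-typical} if
$$|N_G(S_1)\cap\dots\cap N_G(S_a)|=(1\pm\gamma)d^an$$
for all $a\leq h$ and all distinct $(k-1)$-sets $S_1,\dots,S_a$. A $k$-graph on $n$ vertices is {\it $\Delta$-admissible} if it is regular of degree at most $\Delta$, and at least $n/\Delta$ pairs of its vertices lie in exactly one edge. For $\Delta\geq2$, every regular graph of degree between $1$ and $\Delta$ is $\Delta$-admissible. So Theorem \ref{graphs} is a special case of the following.

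\begin{theorem}\label{main}
For all $k,\Delta\geq2$ there are $h$ and $\gamma>0$ such that for every $d_0>0$ and all sufficiently large $n$ the following holds. Let $G$ be a $(\gamma,h,d)$-typical $k$-graph on $n$ vertices with $d_0\leq d\leq1$, and let $H_1,\dots,H_t$ be $\Delta$-admissible $k$-graphs on $n$ vertices, of degrees $r_1,\dots,r_t$. Then $G$ has a coloring of shape $(H_1,\dots,H_t)$ if and only if $G$ is regular of degree $r_1+\dots+r_t$.
\end{theorem}

If $k-\ell$ divides $n$, a {\it Hamilton $\ell$-cycle} is a copy of the $k$-graph on $\mathbb Z_n$ whose edges are the intervals of length $k$ that start at multiples of $k-\ell$. A {\it tight cycle} has $\ell=k-1$, and a {\it wreath} has $k-\ell=\gcd(n,k)$.

\begin{corollary}\label{cor}
Let $k\geq2$, and let $n$ be sufficiently large in terms of $k$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $k\mid\binom{n-1}{k-1}$, then $K_n^k$ decomposes into copies of any given $n$-vertex disjoint union of tight cycles of lengths at least $2k-1$.
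\item For $1\leq\ell<k$, $K_n^k$ decomposes into Hamilton $\ell$-cycles if and only if $(k-\ell)\mid n$ and $\frac{n}{k-\ell}\mid\binom nk$.
\item $K_n^k$ decomposes into wreaths.
\end{enumerate}
\end{corollary}

Part (a) is the hypergraph Oberwolfach conjecture of Glock, K\"uhn and Osthus \cite{GKO}. Part (b) was conjectured by K\"uhn and Osthus \cite{KO}, following Bailey and Stevens \cite{BS} for $\ell=k-1$. Part (c) was conjectured for all $n\geq k$ by Baranyai and Katona (see \cite{PT}). We do not settle that conjecture when $n$ is small compared with $k$. The closest earlier results for $k\geq3$ are the resolvable designs of Keevash \cite{KeevashII}, the approximate decompositions in \cite{EJ,JKS}, and the one-factorizations of dense hypergraphs in \cite{CGL}.

Our starting point is the method of amalgamation and detachment \cite{Hilton,Bahmanian}, as used by Bahmanian and Haghshenas \cite{BH} to extend regular colorings. One identifies vertices, colors the resulting hypergraph by solving an integer system, and separates the vertices again. A detachment controls degrees, but in general it does not control shapes. We amalgamate only vertices that are far apart in a color class and have isomorphic neighborhoods, and we keep these neighborhoods intact. Every detachment of this kind preserves the shape. Different detachments cover different edges, and the right one is found by solving an integer flow problem.

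Several other ideas are borrowed. Absorbing every feasible subgraph of a reserve is the strategy behind the omni-absorbers of Delcourt and Postle \cite{DP}, and our use of expanders is close to Montgomery's templates \cite{Montgomery}. The polynomials in Lemma \ref{detach} are a standard device in design theory (see \cite{Keevashshort}). Embedding by successive perfect matchings comes from \cite{RR,KKOT}, splitting into small random parts is used in \cite{KMP}, and packing random copies one after another is used in \cite{ABHP}. Lemma \ref{uniform} plays the role of regularity boosting \cite{GKLO}.

Section \ref{necsec} treats the necessary conditions and derives Corollary \ref{cor}. Section \ref{sketchsec} reduces Theorem \ref{main} to three lemmas. The classes that are detached are built in Section \ref{col1}, and the remaining classes in Section \ref{col2}. The estimates needed there are proved in Section \ref{ineqsec}.

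We close with notation. We write $S+v$ for $S\cup\{v\}$, $V$ for $V(G)$, and $e(H)$ for the number of edges of $H$. A family of sets, possibly with repetitions, is {\it $\beta$-sparse} if every $T\subseteq V$ with $0\leq|T|\leq k-1$ lies in at most $\beta n^{k-|T|}$ of its members. For a $k$-graph on $V$ it suffices to check $|T|=k-1$. Two vertices are {\it neighbors} if they share an edge, and distances refer to this relation. A set of vertices is {\it scattered} if their pairwise distances are at least four.

The integers $k,\Delta$ are fixed, $h$ is a large constant depending on them, and $\gamma$ is any sufficiently small constant depending on $k,\Delta,h$. We say {\it admissible} and {\it $(\gamma,d)$-typical} for short. Constants in $O(\cdot)$ depend only on $k,\Delta$, while those in $O_d(\cdot)$ may also depend on a lower bound for $d$. As usual, $\alpha\ll\beta$ means that $\alpha$ is sufficiently small in terms of $k,\Delta$ and a lower bound for $\beta$. A probability is {\it negligible} if it is $n^{-\omega(1)}$.

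\section{Necessary Conditions}\label{necsec}
Counting the edges through a set of vertices, one color at a time, gives the following.

\begin{lemma}\label{nec}
Suppose that $G$ has a coloring of shape $(H_1,\dots,H_t)$, where $H_i$ is $r_i$-regular on $n$ vertices. Then
\begin{enumerate}[label=\textup{(N\arabic*)}]
\item $G$ is regular of degree $r_1+\dots+r_t$;
\item if $g$ divides the degree of every $j$-set in every $H_i$, then $g$ divides the degree of every $j$-set in $G$.
\end{enumerate}
\end{lemma}

\begin{remark}\textup{
The condition on pairs in the definition of admissibility cannot be dropped. Let $n\equiv25\pmod{60}$, and let $H$ consist of $n/5$ disjoint copies of $K_5^3$. Its degree $6$ divides $\binom{n-1}2$. But every pair has degree $0$ or $3$ in $H$, and $3\nmid n-2$. So $K_n^3$ fails (N2).
}\end{remark}

The {\it cap} of a vertex $y$ of $H$ is the subhypergraph induced by $y$ and its neighbors, rooted at $y$. We use admissibility through the next lemma.

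\begin{lemma}\label{type}
There is $c=c(k,\Delta)\in(0,1/4)$ such that every admissible $H$ has a scattered set of $\lceil cn\rceil$ vertices whose caps are isomorphic to a single rooted $k$-graph $F$, in which the root $o$ and some other vertex $o'$ lie in exactly one common edge.
\end{lemma}
\begin{proof}
A vertex has fewer than $k\Delta$ neighbors. So at least $n/(k\Delta^2)$ vertices belong to a pair of degree one. There are $O(1)$ possible caps, and balls of radius three have $O(1)$ vertices. Take the most frequent cap among these vertices and choose greedily.
\end{proof}

We call $F$ a {\it type} of $H$, and the vertices of the scattered set its {\it centers}.

\begin{proof}[Proof of Corollary \ref{cor}]
In a cycle on at least $2k-1$ vertices, the first and last vertices of an edge lie in no other common edge. So the $k$-graph in (a) is $k$-admissible of degree $k$, and (a) follows from Theorem \ref{main}. Likewise, if $g$ divides both $k$ and $n$, then a Hamilton $(k-g)$-cycle is $k$-admissible of degree $k/g$. Hence $K_n^k$ decomposes into such cycles whenever
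\begin{equation}\label{div}
\frac kg\ \Big|\ \binom{n-1}{k-1}.
\end{equation}
For (c), take $g=\gcd(n,k)$. Then \eqref{div} follows from $\frac ng\binom{n-1}{k-1}=\frac kg\binom nk$.

In (b), necessity is clear. For sufficiency, take $g=\gcd(k,\ell)$ and $t=\frac{k-\ell}n\binom nk$. Then $t\frac kg=\frac{k-\ell}g\binom{n-1}{k-1}$, which gives \eqref{div}. Sorting the edges of a Hamilton $(k-g)$-cycle by their starting points modulo $k-\ell$ splits it into Hamilton $\ell$-cycles.
\end{proof}

\section{Sketch of Proof}\label{sketchsec}
We set aside a sparse random subgraph $X$ of $G$. A few color classes are then prepared so that they can cover any subgraph of $X$ with the right degrees.

\begin{lemma}\label{absorb}
Let $1/n\ll p\ll\delta\ll d,\gamma$. Let $G$ be $(\gamma,d)$-typical, and let $L_0\subseteq X\subseteq G$, where $X$ is $p$-sparse. Let $(H_i)_{i\in I}$ be $\lfloor\delta n^{k-1}\rfloor$ admissible $k$-graphs with a common type. Then there is a $\sqrt\delta$-sparse $B\subseteq G\setminus X$ such that $B\cup L$ has a coloring of shape $(H_i)_{i\in I}$ for every $L\subseteq X$ with the same vertex degrees as $L_0$.
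\end{lemma}

Most of the other classes are placed by the second lemma. It is essential that $\gamma$ does not depend on $\eps$, since the removal of $B$ disturbs $G$ by much more than $\eps$.

\begin{lemma}\label{bulk}
Let $1/n\ll\eps\ll d,\gamma$. Let $G$ be regular and $(\gamma,d)$-typical, and let $H_1,\dots,H_t$ be admissible, with degrees adding up to the degree of $G$. Then $G$ contains edge-disjoint copies of all but at most $\eps n^{k-1}$ of the $H_i$, such that the unused edges form an $\eps$-sparse $k$-graph.
\end{lemma}

The third lemma completes a small number of partly placed classes.

\begin{lemma}\label{extend}
Let $1/n\ll\delta\ll d,\gamma$, and let $G$ be $(\gamma,d)$-typical. Suppose we are given at most $\delta n^{k-1}$ admissible $k$-graphs $H_i$, sets $J_i\subseteq V(H_i)$ of size at most $\delta n$, and injections $\phi_i:J_i\to V$. Suppose that the nonempty sets $\phi_i(e\cap J_i)$, over all $i$ and all edges $e\not\subseteq J_i$ of $H_i$, form a $\delta$-sparse family. Then the $\phi_i$ extend to bijections $V(H_i)\to V$ under which all the edges $e\not\subseteq J_i$, over all $i$, go to distinct edges of $G$. These edges of $G$ form a $\delta^{2/3}$-sparse $k$-graph.
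\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Necessity is (N1). For sufficiency, choose
$$1/n\ll\eps\ll\eta\ll p\ll\delta\ll d_0,\gamma.$$
Put each edge of $G$ into $X$ independently with probability $p/2$. By Chernoff's bound we may assume that $X$ is $(2\gamma,pd/2)$-typical, and hence $p$-sparse. There are $O(1)$ types, and $t$ is at least the degree of $G$ divided by $\Delta$. So we can choose a set $I_1$ of $\lfloor\delta n^{k-1}\rfloor$ colors with a common type, and a disjoint set $I_2$ of $\lfloor\eta n^{k-1}/2\rfloor$ colors.

By Lemma \ref{extend} with all $J_i$ empty, $X$ has a regular subgraph $X_0$ of degree $\sum_{i\in I_2}r_i$. Apply Lemma \ref{absorb} to $L_0=X\setminus X_0$ and $I_1$ to obtain $B$. Since $B\cup L_0$ is regular of degree $\sum_{i\in I_1}r_i$, the $k$-graph $G\setminus(B\cup X)$ is regular of degree $\sum_{i\notin I_1\cup I_2}r_i$. It is also $(2\gamma,d)$-typical. Apply Lemma \ref{bulk} to it, with the colors outside $I_1\cup I_2$. This leaves a set $I_3$ of at most $\eps n^{k-1}$ colors, and an $\eps$-sparse $k$-graph $G'$ that is regular of degree $\sum_{i\in I_3}r_i$.

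Split $G'$ greedily into matchings $M_i$, $i\in I_2$, each with at most $\sqrt\eps\,n$ edges. This is possible because an edge meets at most $k\eps n^{k-1}$ others, and at most $2\sqrt\eps\,n^{k-1}$ matchings are ever full. For $i\in I_2$, choose one edge through each of $|M_i|$ centers of $H_i$. Let $J_i$ be the union of these edges, and let $\phi_i$ map them onto the edges of $M_i$. No edge of $H_i$ meets two of them. For $i\in I_3$, let $J_i=\varnothing$. The nonempty sets $\phi_i(e\cap J_i)$ form an $O(\eps)$-sparse family. So Lemma \ref{extend}, applied in $X$ with $\eta$ in place of $\delta$, gives $X_1\subseteq X$ and a coloring of $G'\cup X_1$ of shape $(H_i)_{i\in I_2\cup I_3}$.

Now $X_1$ is regular of degree $\sum_{i\in I_2}r_i$, so $L=X\setminus X_1$ has the same degrees as $L_0$. The uncolored edges are those of $B\cup L$, and Lemma \ref{absorb} colors them with $I_1$.
\end{proof}

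\section{Colorings I}\label{col1}
In this section we deduce Lemma \ref{absorb} from Lemma \ref{extend}. Let $F$ be the common type, with $o,o'$ as in Lemma \ref{type}. The vertices in $V$ are {\it old}. We shall create {\it new} vertices freely, and later identify them with old ones.

\subsection{Detachments}
A {\it piece} is obtained from $m$ disjoint copies of $F$ by amalgamating their roots into one vertex $\alpha$. The $m$ copies of $F-o$ are its {\it slots}. To {\it detach} the piece into an $m$-set $A$ of other vertices, we replace $\alpha$ by a different vertex of $A$ in each copy of $F$. Every detachment consists of $m$ disjoint copies of $F$, and all detachments have the same vertex set.

A {\it switch} $(R,A,\mathbf u)$ consists of a $(k-2)$-set $R$, an $m$-set $A$ disjoint from $R$, and a list $\mathbf u=(u_0,\dots,u_{m-1})$ of vertices outside $R\cup A$, with repetitions allowed. A {\it setting} is an ordering $a_0,\dots,a_{m-1}$ of $A$. In this setting the switch {\it takes} the $m$ edges $R+a_j+u_j$.

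\begin{lemma}\label{detach}
For every switch $(R,A,\mathbf u)$ with $m=O(1)$, there are a set $Z$ of $O(1)$ new vertices, a family of $O(1)$ pieces, and a $k$-graph $E$ all of whose edges meet $Z$, such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item each slot lies in $Z\cup R\cup\{u_j\}$ for some $j$;
\item for every setting, the pieces can be detached into $A$ so that they decompose the union of $E$ and the edges taken by the switch.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W=V(F)\setminus\{o\}$, and let $R_0+o+o'$ be the edge through $o$ and $o'$. Choose a prime $q=O(1)$ with $q\geq\max\{m,|W|\}$, and regard $W$ as a subset of $\mathbb F_q$. Put $g(x)=\prod_{w\in R_0+o'}(x-w)$, which has degree $k-1$. For $s,j\in\{0,\dots,m-1\}$ and each polynomial $f$ over $\mathbb F_q$ of degree at most $k-2$, define the slot $(s,j,f)$ by
$$w\mapsto\big(s,\,w,\,f(w)+jg(w)\big)\qquad(w\in W).$$
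Identify the $k-2$ vertices $(0,w,0)$, $w\in R_0$, with the vertices of $R$. All other triples are new vertices, and they form $Z$. Finally, in the slot $(0,j,0)$ replace the vertex $(0,o',0)$ by $u_j$. Then (i) holds. For each $i\in\{0,\dots,m-1\}$ and each $f$, form a piece from the $m$ disjoint slots $(s,\,(i+s)\bmod m,\,f)$.

Given a setting, give the slot $(s,j,f)$ the root $a_j$. This detaches every piece. The edges inside slots do not depend on the setting. They meet $Z$ by (i). They are distinct because two slots share at most $k-1$ vertices: distinct polynomials of degree at most $k-1$ agree in at most $k-1$ points, and two modified slots share only $R$ and possibly one $u_j$.

Now fix an edge $S+o$ of $F$ and the indices $s,j$. Before the modification, as $f$ varies, the images of $S$ run exactly once through the sets $\{(s,w,y_w):w\in S\}$ with $y\in\mathbb F_q^S$. Thus every $a\in A$ is joined exactly once to every such set, whatever the setting. Since $o'$ shares only one edge with $o$, the modification changes just the edges $R+a_j+(0,o',0)$, and turns them into $R+a_j+u_j$. The set of edges removed does not depend on the setting. The unchanged edges meet $Z$, since $|R|=k-2$. This proves (ii).
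\end{proof}

\subsection{Identifying new vertices}
For families of sets that contain new vertices, sparseness still refers only to subsets $T$ of $V$.

\begin{lemma}\label{place}
Let $k\leq C=O(1)$ with $C2^C\leq h$, let $1/n\ll\beta\ll d$, and let $G$ be $(\gamma,d)$-typical. Let $\mathcal B$ be a $\beta$-sparse family of sets of at most $C$ old or new vertices. Suppose that each new vertex lies in at most $C$ members of $\mathcal B$, and in at most $C$ specified {\it conflicting} pairs. Then there is a map $f$ into $V$, fixing the old vertices, such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $f$ is injective on each member and on each conflicting pair;
\item the images of the members form an $O_d(\beta)$-sparse family;
\item distinct $k$-sets that lie in members have distinct images, and those with a new vertex are mapped to edges of $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
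Declare also that two vertices conflict if they lie in members, possibly equal, that share a new vertex. Each new vertex still has $O(1)$ conflicts. We place the new vertices one at a time. For $T\subseteq V$, let $\ell(T)$ count the members whose placed vertices have an image containing $T$. With $Q=8C^22^Cd^{-h}$, we maintain
\begin{equation}\label{load}
\ell(T)\leq\beta Q^{|T|}n^{k-|T|}\qquad(|T|\leq k-1).
\end{equation}

To place $z$, let $\mathcal T$ consist of the images of the sets of at most $k-1$ placed vertices that lie in a member with $z$. Then $|\mathcal T|\leq C2^C$. At least $d^hn/2$ vertices $v$ extend all the $(k-1)$-sets in $\mathcal T$ to edges of $G$. We exclude some of them, using $\sum_{v\notin T}\ell(T+v)\leq C\ell(T)$.

For $T\in\mathcal T$ with $|T|\leq k-2$, exclude $v\notin T$ if $\ell(T+v)$ exceeds half its bound in \eqref{load}. This excludes at most $C2^C\cdot2Cn/Q=d^hn/4$ vertices in all. For $T\in\mathcal T$ with $|T|=k-1$, exclude $v\notin T$ if $\ell(T+v)>0$. This excludes $O_d(\beta n)$ vertices. Finally, exclude the images of the vertices that conflict with $z$. Some $v$ remains, and we set $f(z)=v$.

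This preserves \eqref{load} and (i). A $k$-set completed by $z$ receives an edge of $G$ that is not the image of an earlier $k$-set. Two $k$-sets completed by $z$ receive different edges because of the added conflicts.
\end{proof}

\subsection{Flows}
A {\it unit flow} in a multigraph with oriented edges takes values in $\{0,\pm1\}$. A {\it circulation} is a flow with net outflow zero at every vertex. We use two standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item Every finite set $Z$ carries a multigraph $\Gamma(Z)$, with maximum degree bounded by an absolute constant, in which every function $Z\to\{0,\pm1\}$ with sum zero is the net outflow of a unit flow.
\item An integer circulation $g$ with $|g|\leq s$ is a sum of $s$ unit circulations.
\end{enumerate}
For (F1), take a bounded degree expander \cite{Bollobas}, and repeat its edges so that at least $\min\{|S|,|Z\setminus S|\}$ edges leave each $S\subseteq Z$. Then apply the max-flow min-cut theorem. For (F2), round $g/s$ up or down on each edge to an integer circulation, subtract it from $g$, and use induction.

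Consider the abelian group generated by symbols $[u,v]$, $u,v\in V$, subject to $[u,v]=-[v,u]$ and $[u,u]=0$. For a triple $\tau=(u,v,w)$, put $\partial\tau=[u,v]+[v,w]+[w,u]$.

\begin{lemma}\label{triples}
Let $M$ be a loopless directed multigraph on $V$ with maximum degree at most $D$, and let $1\leq K\leq n$. There is a list of triples of distinct vertices, with each vertex in $O(K^2D+n/K)$ of them, such that every unit circulation $z$ in $M$ satisfies
\begin{equation}\label{fill}
\sum_{uv\in M}z(uv)[u,v]=\sum_\tau\xi_\tau\,\partial\tau
\end{equation}
for some coefficients $\xi_\tau\in\{0,\pm1\}$.
\end{lemma}
\begin{proof}
Split $V$ into $V_1,\dots,V_K$, each of size at most $s=\lceil n/K\rceil$, and split $M$ into $2D$ matchings. A {\it layer} is specified by one of these matchings and an unordered pair of indices $i,i'$, possibly equal. It contains the arcs of that matching between $V_i$ and $V_{i'}$. Assign a vertex $a_\lambda$ to each layer $\lambda$, using no vertex more than $\lceil2DK^2/n\rceil$ times. Choose distinct vertices $b_1,\dots,b_s$. Let $\Gamma_i$ be the multigraph from (F1) on the layers that involve $i$. We list the triples
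\begin{align*}
&(u,v,a_\lambda)&&\text{for each arc $uv$ in a layer }\lambda,\\
&(v,a_\lambda,a_\mu)&&\text{for each $i$, each $v\in V_i$, and each edge $\lambda\mu$ of }\Gamma_i,\\
&(a_\lambda,a_\mu,b_j)&&\text{for each $i$, each $j\leq s$, and each edge $\lambda\mu$ of }\Gamma_i.
\end{align*}
A vertex occurs $O(KD)$ times in the role of $u$ or $v$. Each $a_\lambda$ occurs $O(s)$ times, and each $b_j$ occurs $O(K^2D)$ times. This gives the stated bound.

Let $y(v,\lambda)\in\{0,\pm1\}$ be the net outflow of $z$ at $v$ within the layer $\lambda$. Then $\sum_\lambda y(v,\lambda)=0$ and $\sum_vy(v,\lambda)=0$. Since $[u,v]=\partial(u,v,a_\lambda)+[u,a_\lambda]-[v,a_\lambda]$, the first kind of triple reduces the left side of \eqref{fill} to $\sum_{v,\lambda}y(v,\lambda)[v,a_\lambda]$.

For $v\in V_i$, choose a unit flow $f_v$ in $\Gamma_i$ with net outflow $y(v,\cdot)$. Then
$$\sum_\lambda y(v,\lambda)[v,a_\lambda]=\sum_{\lambda\mu\in\Gamma_i}f_v(\lambda\mu)\big(\partial(v,a_\lambda,a_\mu)-[a_\lambda,a_\mu]\big).$$
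So the second kind of triple leaves $-\sum g(\lambda\mu)[a_\lambda,a_\mu]$, where $g=\sum_vf_v$ is a flow in the edge-disjoint union of the $\Gamma_i$. It is a circulation because $\sum_vy(v,\lambda)=0$, and $|g|\leq s$. Write $g=g_1+\dots+g_s$ as in (F2). Since $g_j$ is a circulation,
$$\sum g_j(\lambda\mu)[a_\lambda,a_\mu]=\sum g_j(\lambda\mu)\,\partial(a_\lambda,a_\mu,b_j).$$
This proves \eqref{fill}. Triples with a repeated vertex have $\partial\tau=0$, and we delete them.
\end{proof}

\subsection{Proof of Lemma \ref{absorb}}
Call $L\subseteq X$ {\it feasible} if it has the same vertex degrees as $L_0$. A {\it selector} is a pair $(S,U)$, where $S$ is a $(k-1)$-set and $U$ is a nonempty set of $O(1)$ other vertices. It {\it offers} the edges $S+u$, $u\in U$. It must {\it choose} one vertex $u\in U$, and it then {\it takes} $S+u$. A family of selectors or switches {\it covers} a $k$-graph if it takes each of its edges once and takes nothing else.

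\medskip\noindent{\it Step 1: Selectors.}
We construct a $k$-graph $E_1\subseteq G\setminus X$ and a family $\mathcal S_1$ of selectors on $V$ that can cover $E_1\cup L$ for every feasible $L$.

For each edge of $\Gamma(X)$, create two disjoint $k$-sets of new vertices and put them in $E_1$. For $e\in X$, let $\mathcal L_e$ consist of $e$ and the $k$-sets belonging to the edges of $\Gamma(X)$ at $e$. Put $n_e=\deg_{\Gamma(X)}(e)+1_{L_0}(e)$. If $L$ is feasible, then $|L|=|L_0|$, so there is a unit flow with net outflow $1_L-1_{L_0}$. If an edge of $\Gamma(X)$ carries flow $f$ away from $e$, allot $1-f$ of its two $k$-sets to $e$, and the others to its other end. Allot $e$ to itself if $e\in L$. Then $e$ receives exactly $n_e$ members of $\mathcal L_e$.

For each $e$ we make $n_e$ separate copies of the following device. Create a new $(k-1)$-set $S$, and a new vertex $u_g$ for each $g\in\mathcal L_e$. Pass from $g=g^0$ to $g^k=S+u_g$ by exchanging one vertex at a time, inserting $u_g$ first. Put $g^1,\dots,g^k$ in $E_1$. For $1\leq j\leq k$, add a selector offering $g^{j-1}$ and $g^j$. Add also the selector $(S,\{u_g:g\in\mathcal L_e\})$.

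The device can cover its own edges together with any one $g\in\mathcal L_e$. Indeed, let the $j$th selector on the path from $g$ take $g^{j-1}$, let the last selector take $g^k$, and on the other paths let each selector take the later of its two edges. Hence all the selectors together can cover $E_1\cup L$.

Each new vertex lies in $O(1)$ edges. The old part of each edge lies in the edge $e\in X$ for which it was created, and each $e$ accounts for $O(1)$ edges. So Lemma \ref{place} applies to $X\cup E_1$. After this identification all vertices are old, and $E_1\subseteq G\setminus X$. Each edge is offered $O(1)$ times, so the offered edges, with multiplicity, form an $O_d(p)$-sparse family. For each feasible $L$ we fix choices that cover $E_1\cup L$.

\medskip\noindent{\it Step 2: Balanced groups.}
We enlarge $E_1$ and $\mathcal S_1$ to $E_2$ and $\mathcal S_2$, so that $\mathcal S_2$ covers $E_2\cup L$. We also split $\mathcal S_2$ into groups of size $O(1)$, in each of which the multiset of chosen vertices does not depend on $L$. We write multisets as formal sums of vertices.

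Suppose that $(S,U)\in\mathcal S_1$ chooses $u_0$ when $L=L_0$. Give it an arc $u_0u$ for each $u\in U\setminus\{u_0\}$. These arcs form a multigraph $M$ of maximum degree $O_d(pn^{k-1})$. For a feasible $L$, let $z(u_0u)=1$ if the selector chooses $u$, and let $z(u_0u)=0$ otherwise. The degrees of $E_1\cup L$ do not depend on $L$, so neither does the sum of all the chosen vertices. This says that $z$ is a circulation. Apply Lemma \ref{triples} with $K=\lceil p^{-1/3}\rceil$. Each vertex lies in $O_d(p^{1/3}n^{k-1})$ arcs and triples.

A {\it term} is either an arc of $M$, with value $z$, or one of the three directed sides of a listed triple $\tau$, with value $-\xi_\tau$. Reversing the direction of a term negates its value. Fix a pair $u,v$, and direct all terms on this pair from $u$ to $v$. By \eqref{fill} their values add up to zero. So they are the net outflows of a unit flow in the multigraph that (F1) provides on these terms.

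For each edge of that multigraph, create two new $(k-1)$-sets $S,S'$, and put $S+u$, $S+v$, $S'+u$, $S'+v$ in $E_2$. Give each of its two ends a copy of the selectors $(S,\{u,v\})$ and $(S',\{u,v\})$. If the edge carries flow $f$ away from one end, then $1+f$ of the two selectors at that end choose $u$, and $1-f$ choose $v$. The selectors at the other end take the remaining two edges. Thus the selectors of a term $uv$ of value $\zeta$ choose a fixed sum of vertices plus $\zeta(u-v)$.

For each triple, group together the selectors of its three sides. Their variable contributions cancel. Group each member of $\mathcal S_1$ with the selectors of its arcs. The member chooses $u_0+\sum_uz(u_0u)(u-u_0)$, and its arcs contribute a fixed sum plus $\sum_uz(u_0u)(u_0-u)$. So these groups are balanced as well.

Each edge added in this step has exactly one old vertex. Hence the edges offered by $\mathcal S_2$ form an $O_d(p^{1/3})$-sparse family.

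\medskip\noindent{\it Step 3: Switches.}
Consider a group $(S_1,U_1),\dots,(S_m,U_m)$, and let $\mathbf u$ list its multiset of chosen vertices. Create a new $(k-2)$-set $R$ and new vertices $a_1,\dots,a_m$. Pass from $S_i=S_i^0$ to $S_i^{k-1}=R+a_i$ by exchanging one vertex at a time, inserting $a_i$ first. Let $E_3$ consist of $E_2$ and, for all groups, the edges $S_i^j+u$ with $1\leq j\leq k-1$ and $u\in U_i$.

If the $j$th exchange removes $b$ and inserts $b'$, add the switch
$$\big(S_i^{j-1}\cap S_i^j,\ U_i,\ (b,b',\dots,b')\big).$$
When the $i$th selector chooses $v_i$, set this switch so that it takes $S_i^{j-1}+v_i$ and all $S_i^j+u$ with $u\in U_i\setminus\{v_i\}$. These switches take each $S_i+v_i$, and all the added edges except the edges $R+a_i+v_i$. Since $v_1,\dots,v_m$ is a rearrangement of $\mathbf u$, those are taken by one more switch, namely $(R,\{a_1,\dots,a_m\},\mathbf u)$. Thus the switches can cover $E_3\cup L$ for every feasible $L$.

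\medskip\noindent{\it Step 4: The color classes.}
Apply Lemma \ref{detach} to every switch, with disjoint sets $Z$. We obtain a $k$-graph $E_4\supseteq E_3$ and a family of pieces that, for every feasible $L$, can be detached so as to decompose $E_4\cup L$.

A {\it block} is the vertex set of a slot together with one vertex from the set $A$ of its switch. By Lemma \ref{detach}(i), the old part of a block lies in an edge offered by the corresponding group. Each group has $O(1)$ blocks, and each new vertex is used by $O(1)$ groups. Let $\mathcal B$ consist of the blocks and the edges of $X$, and let two vertices conflict if they lie in a common detached piece. Apply Lemma \ref{place}. Now all vertices are old, $E_4\subseteq G\setminus X$, and the decompositions remain valid. The blocks form a $\beta$-sparse family with $\beta=O_d(p^{1/3})$.

There are $O(\beta n^k)$ pieces, and each meets $O(\beta n^{k-1})$ others after detachment. Since $\beta\ll\delta$, we can assign them greedily to the colors in $I$ so that each color receives at most $\sqrt\beta\,n$ pieces, and these are vertex-disjoint. Detach the pieces as for $L_0$. For each copy of $F$ assigned to color $i$, choose a separate center of $H_i$ and map its cap onto that copy. This defines $\phi_i$ on a union $J_i$ of caps. No edge of $H_i$ meets two of the caps, so the edges inside $J_i$ are exactly the edges of the caps.

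The nonempty sets $\phi_i(e\cap J_i)$ form an $O(\beta)$-sparse family, and $G\setminus(X\cup E_4)$ is $(2\gamma,d)$-typical. Lemma \ref{extend} completes all the $\phi_i$, using a $\delta^{2/3}$-sparse subgraph $E_5$ of $G\setminus(X\cup E_4)$. Put $B=E_4\cup E_5$, which is $\sqrt\delta$-sparse.

Given a feasible $L$, detach the pieces as for $L$ instead. In each $H_i$ this only permutes the images of the chosen centers. Every edge through a center lies in its cap, so $E_5$ is unaffected and the $i$th class is still a copy of $H_i$. The classes now decompose $B\cup L$. \qed

\section{Colorings II}\label{col2}
In this section we prove Lemmas \ref{bulk} and \ref{extend}, using Lemmas \ref{bijection} and \ref{poincare} from the next section. We need three classical results.
\begin{itemize}
\item A doubly stochastic matrix is the expectation of a random permutation matrix (Birkhoff's theorem).
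\item A graph of maximum degree less than $D$ has a partition into $D$ independent sets whose sizes differ by at most one \cite{HS}.
\item If a martingale has increments bounded by $b$ in absolute value, and its conditional variances add up to at most $v$, then it ever moves by $x$ or more with probability at most $2\exp(-x^2/(2v+2bx))$ (Freedman's inequality \cite{Freedman}).
\end{itemize}

\subsection{A random color class}
Let $1/n\ll\delta\ll d,\gamma$, let $G$ be $(\gamma,d)$-typical, and let $H$ be admissible. Suppose that an injection $\phi$ is given on a set $J$ of at most $\delta n$ vertices of $H$. By \cite{HS}, we can split $V(H)\setminus J$ into $T=O(1)$ scattered sets $Y_1,\dots,Y_T$ whose sizes $m_j$ satisfy $n=O(m_j)$. If $J=\varnothing$, we take $Y_T$ to be the set of centers.

Split $V\setminus\phi(J)$ uniformly at random into sets $V_j$ of sizes $m_j$. In round $j$ we map $Y_j$ onto $V_j$. For $y\in Y_j$ and $v\in V_j$, put
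$$a(y,v)=\prod_e d^{-1}\,1\big[\phi(e\setminus\{y\})+v\in G\big],$$
where $e$ runs over the edges through $y$ whose other vertices are already embedded. We extend $\phi$ by the random bijection of Lemma \ref{bijection}, with $\eta=C^j\gamma$ for a suitable constant $C=O(1)$. The procedure fails if the hypotheses of that lemma are violated, or if it produces no bijection. On success, every edge not inside $J$ is mapped into $G$.

\begin{lemma}\label{random}
The procedure fails with negligible probability. Conditional on success, the following hold for every $W\subseteq V(H)\setminus J$ with $|W|\leq2k\Delta$ and every injection $\psi:W\to V$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\PP(\phi|_W=\psi)=O_d(n^{-|W|})$.
\item If $J=\varnothing$ and $\psi$ embeds $H[W]$ in $G$, then
$$\PP(\phi|_W=\psi)=(1\pm O(\gamma))\,n^{-|W|}d^{-e(H[W])}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
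By Hoeffding's inequality \cite{Hoeffding}, apart from an event of negligible probability,
\begin{equation}\label{parts}
|N_G(S_1)\cap\dots\cap N_G(S_q)\cap V_j|=(1\pm2\gamma)d^qm_j
\end{equation}
for all $j$, all $q\leq2\Delta$, and all distinct $S_1,\dots,S_q$. Vertices of $Y_j$ have disjoint neighborhoods, so \eqref{parts} gives the first two conditions in \eqref{means} below. We obtain the third condition together with (a) and (b).

Say that $\psi$ is {\it compatible} if $\psi(W\cap Y_j)\subseteq V_j$ for all $j$. Call an edge {\it pending} if it has an unembedded vertex, and all its unembedded vertices are in $W$. For a compatible $\psi$, define after round $j$
$$M_j(\psi)=\prod_{i\leq j}\ \prod_{y\in W\cap Y_i}m_i\,1[\phi(y)=\psi(y)]\ \cdot\prod_{e\text{ pending}}d^{-1}\,1[\bar\phi(e)\in G].$$
Here $\bar\phi$ extends $\phi$ by $\psi$ on the unembedded part of $W$. It is injective. If $M_{j-1}(\psi)=0$, then $M_j(\psi)=0$. Otherwise, since an edge has at most one vertex in $Y_j$,
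\begin{equation}\label{step}
M_j(\psi)=M_{j-1}(\psi)\prod_{y\in Y_j}f_y(\phi(y)),
\end{equation}
where the functions $f_y$ are as follows. For $y\in W$, we have $f_y(v)=m_j1[v=\psi(y)]/a(y,\psi(y))$. For $y\notin W$, $f_y$ is the product of the factors of the edges through $y$ that become pending. Only $O(1)$ of the $f_y$ are different from the constant $1$. In both cases
\begin{equation}\label{one}
\frac1{m_j}\sum_{v\in V_j}a(y,v)f_y(v)=1\pm2\gamma.
\end{equation}
For $y\notin W$ this is \eqref{parts}, because distinct edges through $y$ give distinct $(k-1)$-sets.

First let $W=\{y\}$ with $y\in Y_i$, and let $\psi(y)=v\in V_i$. Write $M_j(y,v)$ for $M_j(\psi)$, and note that $M_{i-1}(y,v)=a(y,v)$. We have $M_0(y,v)=1$ unless $y$ has a neighbor in $J$, and $M_0(y,v)\leq d^{-\Delta}$ always. So $\sum_{y\in Y_i}M_0(y,v)=(1\pm\gamma)m_i$.

For $j<i$, the pairs of neighbors between $Y_j$ and $Y_i$ form a matching. By \eqref{step}, given the earlier rounds, $\sum_{y\in Y_i}M_j(y,v)$ is a nonnegative constant plus a sum of the form in Lemma \ref{bijection}(b). By \eqref{one}, round $j$ changes it by a factor $1\pm O(C^j\gamma)$, apart from an event of negligible probability. The implied constant does not depend on $C$. For large $C$, induction and a union bound over $v$ now give the third condition in \eqref{means} in every round.

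For general $W$, put $M_j=0$ after a failure. Equations \eqref{step} and \eqref{one} and Lemma \ref{bijection}(a) show that each round multiplies the expectation of $M_j(\psi)$ by $1\pm O(\gamma)$, up to a negligible additive error. In this calculation, tuples with a repeated image contribute $o(1)$, since $\psi$ is injective and $f_y$ is bounded for $y\notin W$. If $\psi$ avoids $\phi(J)$, it is compatible with probability
$$(1\pm O(\delta))\prod_j(m_j/n)^{|W\cap Y_j|}.$$
Since $M_T(\psi)=1[\phi|_W=\psi]\prod_jm_j^{|W\cap Y_j|}$, we obtain
$$\PP(\phi|_W=\psi)=(1\pm O(\gamma))\,n^{-|W|}M_0(\psi).$$
Now $M_0(\psi)=O_d(1)$, and in (b) it equals $d^{-e(H[W])}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{extend}]
Complete the $\phi_i$ one at a time in the unused part of $G$, by the procedure above conditioned on success. Stop if some $(k-1)$-set lies in more than $\delta^{2/3}n$ used edges. Until then, the unused part is $(2\gamma,d)$-typical.

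Fix a $(k-1)$-set $S$. Let $e\not\subseteq J_i$ be an edge of $H_i$, and put $S'=S\cap\phi_i(e\cap J_i)$. By Lemma \ref{random}(a), the image of $e$ contains $S$ with conditional probability $O_d(n^{|S'|-k+1})$. For each $S'$ there are $O(\delta n^{k-|S'|})$ such pairs $(i,e)$. So the expected increments of the used degree of $S$ add up to $O_d(\delta n)$. Each increment is at most $\Delta$. By Freedman's inequality and a union bound over $S$, we stop with probability $o(1)$.
\end{proof}

\subsection{Uniform color classes}
The errors $O(\gamma)$ in Lemma \ref{random} would accumulate over a long sequence of classes. We remove them by changing the last round.

\begin{lemma}\label{uniform}
Let $1/n\ll d,\gamma$. Let $G$ be regular and $(\gamma,d)$-typical, and let $H$ be admissible. There is a random copy of $H$ in $G$ that contains each edge with probability exactly $e(H)/e(G)$, and contains any two distinct intersecting edges with probability $O_d(n^{-k})$.
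\end{lemma}
\begin{proof}
Let $H$ have degree $r$ and type $F$, with $f=|V(F)|$. Fix an isomorphism from $F$ to the cap of each center. Consider all distributions on copies of $H$ that satisfy the bound on intersecting edges, with a sufficiently large implied constant. Their vectors $\mu$ of edge probabilities form a compact convex set. Suppose that it misses the constant vector $\mu^*=e(H)/e(G)$. Then some $w:G\to\mathbb R$ satisfies
\begin{equation}\label{sep}
\langle w,\mu-\mu^*\rangle>0\quad\text{for every such }\mu.
\end{equation}
Both $\mu$ and $\mu^*$ have sum $r$ at each vertex. So subtracting an {\it additive} function $e\mapsto\sum_{v\in e}\alpha(v)$ from $w$ preserves \eqref{sep}. Let $\|w\|$ be the average of $|w|$ over the edges of $G$. With $\Omega$, $w(\omega)$ and $\sigma(w)$ as in Lemma \ref{poincare}, we may therefore assume that $\|w\|=O(\sigma(w))$.

Run the procedure with $J=\varnothing$, conditioned on success, and let $\mu_0$ be its vector of edge probabilities. By Lemma \ref{random}(b), $\mu_0=(1\pm O(\gamma))\mu^*$. Hence
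\begin{equation}\label{base}
\langle w,\mu_0-\mu^*\rangle\leq O(\gamma n\,\sigma(w)).
\end{equation}

Condition on the partition of $V$ and the first $T-1$ rounds, and put $m=m_T$. In the last round $a(y,v)\in\{0,d^{-r}\}$. The matrix $b(y,v)=\PP(\phi(y)=v)$ is doubly stochastic, and equals $(1\pm O(\gamma))a(y,v)/m$. A {\it rectangle} is a tuple $(y,y',x,x')$ of distinct vertices, with $y,y'\in Y_T$ and $x,x'\in V_T$, such that $a>0$ on $\{y,y'\}\times\{x,x'\}$. The images of the neighborhoods of $y$ and $y'$, together with $x$ and $x'$, give an embedding $\omega$ of $\Omega$. For every rectangle, add to $b$ the matrix
$$-\kappa\,\operatorname{sgn}(w(\omega))\,\big(1_{yx}+1_{y'x'}-1_{yx'}-1_{y'x}\big),\qquad\kappa=\frac{1}{10\,d^{4r}m^3}.$$
By \eqref{means}, an entry belongs to at most $5d^{3r}m^2$ rectangles, so it changes by at most $d^{-r}/(2m)$. The result is doubly stochastic, vanishes where $a$ does, and has entries at most $2d^{-r}/m$. Carry out the last round according to this matrix, using Birkhoff's theorem. Let $\mu_1$ be the new vector of edge probabilities.

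There are $O(n)$ pairs of intersecting edges in $H$. Each spans at least $k+1$ vertices, of which at most one is in $Y_T$. By Lemma \ref{random}(a) and the bound on the entries, the new distribution satisfies the required bound on intersecting edges.

Each rectangle lowers the expected weight of the copy by $\kappa|w(\omega)|$. The number of embeddings of $\Omega$ in $G$ is
$$N=(1\pm O(\gamma))\,n^{2f}d^{2e(F)+2r}.$$
Fix one of them, $\omega$, and distinct $y,y'\in Y_T$. By Lemma \ref{random}(b), with probability at least $\frac12n^{-2f}d^{-2e(F)}$ the original procedure maps the two caps according to $\omega$, with $y\mapsto x$ and $y'\mapsto x'$. For this to happen, $(y,y',x,x')$ must be a rectangle giving $\omega$. Once it is, the last round makes these two assignments with probability at most $2d^{-2r}m^{-2}$, by Lemma \ref{bijection}(a). So this rectangle arises and gives $\omega$ with probability at least $d^{4r}m^2/(8N)$. Summing over $y,y',\omega$,
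$$\langle w,\mu_0-\mu_1\rangle\geq\kappa\,m(m-1)\,\frac{d^{4r}m^2}{8}\,\sigma(w)=\frac{m-1}{80}\,\sigma(w).$$
As $m\geq cn$ and $\gamma$ is small in terms of $k,\Delta$, this and \eqref{base} give $\langle w,\mu_1-\mu^*\rangle\leq0$. This contradicts \eqref{sep}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bulk}]
Let $G_0=G$. Obtain $G_i$ from $G_{i-1}$ by deleting the random copy of $H_i$ from Lemma \ref{uniform}. Each $G_i$ is regular, and the numbers $d_i=d\,e(G_i)/e(G)$ are determined in advance. Stop when $d_i\leq\eps/2$, or when $G_i$ is not $(2\gamma,d_i)$-typical. In this proof, implied constants may depend on $\eps$.

Fix distinct $(k-1)$-sets $S_1,\dots,S_q$ with $q\leq h$, and let $N_i$ be the size of their common neighborhood in $G_i$. Put $\pi_i=e(H_i)/e(G_{i-1})=O(n^{1-k})$. A common neighbor $v$ is lost when one of the $q$ intersecting edges $S_j+v$ is deleted. So before the process stops,
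\begin{align*}
\E[N_i\mid G_0,\dots,G_{i-1}]&=N_{i-1}\big(1-q\pi_i+O(n^{-k})\big),\\
d_i^q&=d_{i-1}^q\big(1-q\pi_i+O(n^{-k})\big).
\end{align*}
The increments of $N_i/d_i^q$ are therefore $O(1)$, with conditional means $O(n^{1-k})$ and conditional variances $O(n^{2-k})$. There are $O(n^{k-1})$ steps. By Freedman's inequality, $N_i/d_i^q$ stays within $n^{2/3}$ of $N_0/d^q$, apart from an event of negligible probability.

By a union bound, there is an outcome in which typicality never fails. It ends with $d_i\leq\eps/2$, and then $G_i$ is $\eps$-sparse. The number of unused colors is at most the degree of $G_i$, which is at most $\eps n^{k-1}$.
\end{proof}

\section{Inequalities}\label{ineqsec}
It remains to prove the two estimates used in Section \ref{col2}. Their proofs do not rely on the preceding sections.

\begin{lemma}\label{bijection}
Let $1/m\ll\eta,1/\Lambda$, where $\eta$ is small. Let $Y,U$ be sets of size $m$, and let $a:Y\times U\to\{0\}\cup[1,\Lambda]$ satisfy
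\begin{equation}\label{means}
\frac1m\sum_ua(y,u),\quad\frac1m\sum_ua(y,u)a(y',u),\quad\frac1m\sum_za(z,v)\ \in\ [1-\eta,1+\eta]
\end{equation}
for all distinct $y,y'\in Y$ and all $v\in U$. There is a random procedure that, with probability $1-m^{-\omega(1)}$, produces a bijection $\pi:Y\to U$ with $a(y,\pi(y))>0$ for all $y$. It has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $q=O(1)$, distinct $y_1,\dots,y_q$, and distinct $v_1,\dots,v_q$,
$$\PP\big(\pi(y_i)=v_i\text{ for all }i\big)=(1\pm O(\eta))\prod_i\frac{a(y_i,v_i)}m.$$
\item For each $f:Y\times U\to[0,\Lambda]$, with probability $1-m^{-\omega(1)}$,
$$\sum_yf(y,\pi(y))=\frac{1\pm O(\eta)}m\sum_{y,v}a(y,v)f(y,v)+o(m).$$
\end{enumerate}
The constants in $O(\eta)$ do not depend on $\Lambda$.
\end{lemma}
\begin{proof}
First we show that \eqref{means} yields a doubly stochastic matrix $b=(1\pm O(\eta))a/m$. Let $b_0(y,v)=a(y,v)/\sum_za(z,v)$. Its column sums are $1$, and its row sums $\rho_y=1\pm O(\eta)$ have average $1$. Put
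$$b(y,v)=b_0(y,v)+\sum_{z\neq y}\frac{\rho_z-\rho_y}m\cdot\frac{a(y,v)a(z,v)}{\sum_ua(y,u)a(z,u)}.$$
The correction has column sums $0$ by antisymmetry, and row sums $1-\rho_y$. By \eqref{means}, its size is $O(\eta)a(y,v)/m$.

Let $s=\lceil\log^2m\rceil$. Split $Y$ and $U$ independently and uniformly into parts $Y^j$ and $U^j$, where $|Y^j|=|U^j|\in\{s,s+1\}$. By Hoeffding's inequality for sampling without replacement, the average of a given bounded function on a part is within $s^{-1/8}$ of its overall average, with probability $1-m^{-\omega(1)}$. So with such probability every pair $Y^j,U^j$ satisfies \eqref{means} with $2\eta$ in place of $\eta$. On each pair, take the matrix just constructed and choose a bijection by Birkhoff's theorem, independently for different $j$.

In (a) we may assume that all $a(y_i,v_i)\geq1$. With probability $(1+o(1))(s/m)^q$, the $y_i$ lie in different parts and each $v_i$ lies in the part paired with that of $y_i$. This case contributes the stated amount. If the $y_i$ occupy only $q'<q$ parts, the contribution is $O((s/m)^{2q-q'})=o(m^{-q})$.

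For (b), we may also assume that the average of $a(y,\cdot)f(y,\cdot)$ on each $U^j$ is within $o(1)$ of its average on $U$, for every $y$. Given the parts, the sum in (b) then has the stated expectation. It is a sum of at most $m/s$ independent variables in $[0,(s+1)\Lambda]$, so Hoeffding's inequality completes the proof.
\end{proof}

Let $F$ be a type, with vertices $o,o'$ as in Lemma \ref{type}, and let $P=\{S:S+o\in F\}$. Take two disjoint copies of $F-o$, with corresponding copies $P_1,P_2$ of $P$. Add two vertices $x,x'$, and the edges $S+x$ and $S+x'$ for all $S\in P_1\cup P_2$. Call the resulting $k$-graph $\Omega$. For $w:G\to\mathbb R$, put $D_S(x,x')=w(S+x)-w(S+x')$. For an embedding $\omega$ of $\Omega$ in $G$, whose vertices we identify with their images, put
$$w(\omega)=\sum_{S\in P_1}D_S(x,x')-\sum_{S\in P_2}D_S(x,x').$$
This is the difference in weight between the two ways of detaching an amalgamated root into $x$ and $x'$. Let $\sigma(w)$ be the average of $|w(\omega)|$ over all embeddings. Recall that $\|w\|$ is the average of $|w|$ over the edges of $G$.

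\begin{lemma}\label{poincare}
Let $1/n\ll d,\gamma$, and let $G$ be $(\gamma,d)$-typical. For every $w:G\to\mathbb R$ there is an additive function $w_0$ with $\|w-w_0\|=O(\sigma(w))$. The implied constant does not depend on $d$.
\end{lemma}
\begin{proof}
Write $\sigma=\sigma(w)$. Expectations are over uniformly random embeddings in $G$ of the small $k$-graph under discussion. We use two observations.

First, let $\Pi'$ be an induced subhypergraph of a $k$-graph $\Pi$ on $O(1)$ vertices. Adding vertices one at a time shows that every embedding of $\Pi'$ has
$$(1\pm O(\gamma))\,n^{|V(\Pi)|-|V(\Pi')|}d^{e(\Pi)-e(\Pi')}$$
extensions to $\Pi$. So for a nonnegative function of the embedding of $\Pi'$, the expectations over $\Pi$ and over $\Pi'$ agree within a factor of two.

Second, let $f$ be a function on a family of tuples, each of which meets only an $o(1)$ fraction of the family. If $S,S'$ is a random disjoint pair from the family, then
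\begin{equation}\label{jensen}
\E|f-\E f|\leq2\,\E|f(S)-f(S')|.
\end{equation}
Indeed, for independent $S,S'$ this holds without the factor two by Jensen's inequality, and intersecting pairs contribute $o(\E|f-\E f|)$.

Add to $\Omega$ a duplicate of the first copy of $o'$, with the same link. The result contains two induced copies of $\Omega$. As $o'$ lies in just one member of $P$, their values $w(\omega)$ differ by $D_S(x,x')-D_{S'}(x,x')$, where $|S\cap S'|=k-2$. The four edges in this expression form an induced subhypergraph, since no edge contains both $x,x'$ or both duplicates. Hence
\begin{equation}\label{square}
\E|D_S(x,x')-D_{S'}(x,x')|=O(\sigma).
\end{equation}

Next, take $3(k-1)$ vertices in a row, and join each set of $k-1$ consecutive vertices to $x$ and to $x'$. Two successive sets induce, with $x,x'$, the four edges just considered. The first and last sets induce, with $x,x'$, only their own four edges. By the triangle inequality, \eqref{square} also holds for disjoint $S,S'$. Let $\beta(x,x')$ be the average of $D_S(x,x')$ over all $S$ for which it is defined, and put $\beta(x,x)=0$. Applying \eqref{jensen} for each pair $x,x'$ gives
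\begin{equation}\label{beta}
\E|D_S(x,x')-\beta(x,x')|=O(\sigma).
\end{equation}

On three edges $S+x$, $S+x'$, $S+x''$, the three cyclic differences $D_S$ add up to zero. So \eqref{beta} gives
$$\E|\beta(x,x')+\beta(x',x'')+\beta(x'',x)|=O(\sigma)$$
for random distinct vertices. The expression vanishes when two of the vertices coincide, because $\beta$ is antisymmetric. Let $\alpha(x)$ be the average of $\beta(x,x'')$ over $x''\in V$. Averaging over $x''$ gives $\E|\beta(x,x')-\alpha(x)+\alpha(x')|=O(\sigma)$. By \eqref{beta}, the function $w'(e)=w(e)-\sum_{v\in e}\alpha(v)$ therefore satisfies
$$\E|w'(S+x)-w'(S+x')|=O(\sigma).$$

Finally, take $3k$ vertices in a row, with every $k$ consecutive vertices forming an edge. Any two successive edges form an induced subhypergraph, and so do the first and the last. Thus $\E|w'(e)-w'(e')|=O(\sigma)$ for random disjoint edges $e,e'$. By \eqref{jensen}, $\|w'-\E w'\|=O(\sigma)$. Constant functions are additive, so the lemma follows.
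\end{proof}

\end{document}
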